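# The QMA communication complexity of set disjointness is Θ(√n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Set disjointness on $n$ elements can be solved at cost about $\sqrt n$ in two unrelated ways: by quantum search, or by a classical Merlin–Arthur protocol. In 2011 Klauck asked whether the two can be combined, and proved a lower bound of $\Omega(n^{1/3})$ for quantum Merlin–Arthur (QMA) protocols. We prove the optimal bound $\Omega(\sqrt n)$, even with unlimited prior entanglement. We also determine the whole tradeoff up to constant factors: with a proof of $m\le n$ qubits, the optimal communication is $\Theta(n/(m+\sqrt n))$. The lower bound extends the rectangle method for classical Merlin–Arthur protocols, with weakly entangled states in place of large rectangles.

## 1. Introduction

In $\mathrm{DISJ}_n$, Alice holds $x\subseteq[n]$, Bob holds $y\subseteq[n]$, and they must accept exactly when $x\cap y=\emptyset$. We identify sets with bit strings. The problem $\mathrm{UDISJ}_n$ adds the promise $|x\cap y|\le1$.

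In a QMA protocol [RS04], the players receive an $m$-qubit proof from an untrusted prover who knows both inputs. They then exchange $c$ qubits. The QMA complexity of a problem is the least possible $m+c$.

### Previous results

- **Quantum communication without a proof.** The complexity is $\Theta(\sqrt n)$ [Raz03, AA05]. For $r$ messages, the lower bound $\Omega(n/r^2)$ of [JRS03] was improved to $\Omega(n/(r\log^8r))$ in [BGKMT15], and recently to $\Omega(n/r)$ by Yao and Zhou [YZ26].
- **Classical communication with a proof.** Klauck [Kla03] proved the lower bound $\Omega(\sqrt n)$. Aaronson and Wigderson [AW09] gave an $O(\sqrt n\log n)$ protocol, which Chen [Che20] improved to $O(\sqrt{n\log n\log\log n})$. Rubinstein [Rub18] achieved proof length $O((n/d)\log d)$ with communication $O(d\log d)$.
- **Quantum communication with a quantum proof.** Klauck [Kla11] proved $(m+1)c^2=\Omega(n)$, and hence $\mathrm{QMA}(\mathrm{DISJ}_n)=\Omega(n^{1/3})$. He asked whether this is tight, and whether the protocols of [AA05] and [AW09] can be combined into a cheaper one.

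To my knowledge, $\Omega(n^{1/3})$ and $O(\sqrt n)$ have remained the best bounds on $\mathrm{QMA}(\mathrm{DISJ}_n)$.

### New results

**Theorem 1.** *Consider a QMA protocol for $\mathrm{UDISJ}_n$ with an $m$-qubit proof, arbitrary prior entanglement, and messages of $c_1,\dots,c_r$ qubits. Put $c=\sum_tc_t$. Then*
$$\sqrt{(m+1)c}+\sum_{t=1}^r\sqrt{c_t}\ \ge\ \frac{\sqrt n}{800}.$$
*In particular, $(m+r)\,c=\Omega(n)$.*

At $m=0$ the last statement is the known bound of [YZ26]. The new content is the dependence on the proof length.

**Theorem 2.** *For every integer $1\le d\le n$, $\mathrm{DISJ}_n$ has a protocol with shared randomness, a classical proof of $O(n/d)$ bits, and $O(d)$ qubits of communication.*

**Corollary 3.** *$\mathrm{QMA}(\mathrm{DISJ}_n)=\Theta(\sqrt n)$, with or without prior entanglement. If shared randomness or entanglement is allowed, then for every $0\le m\le n$ the least communication with an $m$-qubit proof is*
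$$\Theta\!\left(\frac{n}{m+\sqrt n}\right).$$

Thus a quantum proof of length $O(\sqrt n)$ saves at most a constant factor in communication. At every proof length, classical proofs are optimal up to a constant factor.

### The idea

We start from Klauck's classical argument [Kla03]. Repeat the verifier $O(m)$ times, so that one can afford to guess the proof. This yields a rectangle of measure $2^{-O(mc)}$ consisting almost entirely of disjoint pairs. Razborov's corruption lemma [Raz92] then forces $mc=\Omega(n)$.

The quantum argument of [Kla11] also amplifies, using [MW05], and guesses the proof. It then bounds the cost of the resulting proof-free protocol. This remains the standard route to QMA lower bounds; see [BJK26]. For disjointness it stops at the exponent $1/3$, because quantum search with error $2^{-m}$ needs only $O(\sqrt{nm})$ queries [BCWZ99].

We use the amplified verifier only to *build* the rectangle, and we *test* the rectangle with the original verifier. Our rectangle is a superposition of disjoint inputs together with good proofs, and its entanglement is $O(mc)$ (Section 3). We then prove a corruption lemma for such states (Sections 4–6). If the protocol is too cheap, two local operators turn the state into a superposition of intersecting inputs, with proofs that are still accepted too often. The state is charged once, for its entanglement, regardless of how many rounds the amplification took.

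Several ingredients have earlier sources. The input distribution is that of [BJKS04]. Combining two local operators to reach the input $(1,1)$ follows [JRS03]. Section 4 uses the resolvent representation of relative entropy (see [Pet03]). Yao and Zhou [YZ26] used that representation, together with completing the square, to control the effect of a single message.

## 2. Preliminaries

All spaces are finite-dimensional. **Vectors and positive operators need not be normalized.** We write $\psi_B$ for the marginal of $|\psi\rangle\langle\psi|$ on $B$, and $\|\cdot\|_2$ for the Frobenius norm. A contraction is an operator of norm at most one. Identity tensor factors are often omitted.

### Protocols

The proof occupies a register $W=W_A\otimes W_B$ of $m$ qubits, divided between the players in any fixed way. The players also share a unit vector $\eta\in E_A\otimes E_B$. It is independent of the inputs and in tensor product with the proof. As usual, randomness and intermediate measurements are purified.

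In step $t=1,\dots,r$, a designated player applies a local isometry depending on that player's input, and sends $c_t\ge1$ qubits. Finally one player, say Bob, applies such an isometry and measures a fixed accepting projector $\Pi$.

Let $V_{xy}$ be the overall isometry. The acceptance operator on $W$ is
$$M_{xy}=\langle\eta|V_{xy}^\dagger\Pi V_{xy}|\eta\rangle,\qquad 0\le M_{xy}\le I.$$
Correctness for $\mathrm{UDISJ}_n$ means that $\|M_{xy}\|\ge2/3$ if $x\cap y=\emptyset$, and $\|M_{xy}\|\le1/3$ if $|x\cap y|=1$. Necessarily $r\ge1$, since otherwise $M_{xy}$ does not depend on $x$.

### Entropy

For positive semidefinite $\rho,\sigma$ with $\operatorname{supp}\rho\subseteq\operatorname{supp}\sigma$, put
$$S(\rho)=-\operatorname{tr}\rho\ln\rho,\qquad D(\rho\|\sigma)=\operatorname{tr}\rho(\ln\rho-\ln\sigma)-\operatorname{tr}\rho+\operatorname{tr}\sigma .$$
If $\rho$ and $\sigma$ have eigenbases $(u_i)$ and $(v_j)$ with eigenvalues $(p_i)$ and $(q_j)$, then
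$$D(\rho\|\sigma)=\sum_{i,j}|\langle u_i|v_j\rangle|^2\Big(p_i\ln\frac{p_i}{q_j}-p_i+q_j\Big).\tag{1}$$
Terms with $q_j=0$ are zero, since then $p_i=0$ or $\langle u_i|v_j\rangle=0$. The scalar inequality $p\ln(p/q)-p+q\ge(\sqrt p-\sqrt q)^2$ gives
$$D(\rho\|\sigma)\ge\|\sqrt\rho-\sqrt\sigma\|_2^2.$$

For a finite family of positive semidefinite operators $\rho(x)$, with $x$ uniform, define
$$\chi(\rho)=S(\mathbb E_x\rho(x))-\mathbb E_xS(\rho(x)).$$
We use three standard facts.

**(E1)** We have $\chi(a\rho)=a\chi(\rho)$ for $a>0$. Applying a common isometry, or tensoring with a fixed density operator, leaves $\chi$ unchanged.

**(E2)** For a pair $\rho^0,\rho^1$ with average $\bar\rho$,
$$2\chi=D(\rho^0\|\bar\rho)+D(\rho^1\|\bar\rho).$$
Hence $\|\sqrt{\rho^0}-\sqrt{\rho^1}\|_2\le2\sqrt\chi$. By monotonicity of relative entropy, a partial trace increases neither of the two terms.

**(E3)** Tracing out $q$ qubits changes $\chi$ by at most $2q\ln2\cdot\mathbb E_x\operatorname{tr}\rho(x)$. This follows from $|S(\rho_{BC})-S(\rho_B)|\le\operatorname{tr}\rho\cdot\ln\dim C$.

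## 3. From proofs to entangled rectangles

Fix a protocol as in Theorem 1. Give Alice a copy $W_A'$ of the register $W_A$, and give Bob a copy $W_B'$ of $W_B$. Let $\Phi_A$ and $\Phi_B$ be maximally entangled unit vectors on $W_AW_A'$ and $W_BW_B'$. Define
$$k=2(m+1),\qquad w_{xy}=M_{xy}^{\,k}(\Phi_A\otimes\Phi_B),\qquad\theta=2^{-m}(2/3)^{2k}.$$

**Lemma 4.**

(a) *If $x\cap y=\emptyset$, then $\theta\le\|w_{xy}\|^2\le1$ and $\langle w_{xy}|M_{xy}|w_{xy}\rangle\ge\frac12\|w_{xy}\|^2$.*

(b) *Let $\mathcal X\times\mathcal Y$ be a nonempty rectangle of disjoint pairs. For $x\in\mathcal X$, let $\rho(x)$ be Bob's marginal of $|\mathcal Y|^{-1/2}\sum_{y\in\mathcal Y}|y\rangle w_{xy}$, where Bob holds $|y\rangle$. Then*
$$\chi(\rho)\le11(m+1)c\cdot\mathbb E_{(x,y)\in\mathcal X\times\mathcal Y}\|w_{xy}\|^2 .$$
*The same holds with the players exchanged.*

*Proof.* (a) Let $\lambda$ be uniform among the $2^m$ eigenvalues of $M_{xy}$. Then $\|w_{xy}\|^2=\mathbb E\lambda^{2k}\in[\theta,1]$. By Jensen's inequality,
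$$\frac{\langle w_{xy}|M_{xy}|w_{xy}\rangle}{\|w_{xy}\|^2}=\frac{\mathbb E\lambda^{2k+1}}{\mathbb E\lambda^{2k}}\ge(\mathbb E\lambda^{2k})^{1/(2k)}\ge\frac23\,2^{-1/4}>\frac12 .$$

(b) Let
$$\Psi=(|\mathcal X||\mathcal Y|)^{-1/2}\sum_{x,y}|x\rangle|y\rangle w_{xy},$$
where Alice holds $|x\rangle$. Write $\|\Psi\|_*$ for the sum of its Schmidt coefficients between the players. This is the trace norm of $\Psi$ viewed as a matrix. Adapting an argument of [LS09], we first show
$$\|\Psi\|_*\le4^{ck}.\tag{2}$$

Expanding every message in the computational basis writes $V_{xy}$ as a sum of $2^c$ tensor products. In each product, Alice's factor is a contraction depending only on $x$, and Bob's is a contraction depending only on $y$. So $G=V_{xy}^\dagger\Pi V_{xy}$ is a sum of $4^c$ such products.

Take $k$ copies of $E_AE_B$, and let $G^{(l)}$ act as $G$ on $W$ and the $l$-th copy. Then
$$M_{xy}^{\,k}=\langle\eta^{\otimes k}|G^{(1)}\cdots G^{(k)}|\eta^{\otimes k}\rangle .$$
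This is a sum of $4^{ck}$ terms $\langle\eta^{\otimes k}|P(x)\otimes Q(y)|\eta^{\otimes k}\rangle$, with $P(x)$ and $Q(y)$ contractions.

Write $\eta^{\otimes k}=\sum_is_i|i\rangle|i\rangle$ in Schmidt form, so that $\sum_is_i^2=1$. One term contributes $\sum_{i,j}s_is_j\,f_{ij}\otimes g_{ij}$ to $\Psi$, where
$$f_{ij}=|\mathcal X|^{-1/2}\sum_x|x\rangle\otimes\langle i|P(x)|j\rangle\Phi_A,\qquad g_{ij}=|\mathcal Y|^{-1/2}\sum_y|y\rangle\otimes\langle i|Q(y)|j\rangle\Phi_B .$$
We have $\|f_{ij}\|^2=\mathbb E_x\|\langle i|P(x)|j\rangle\|_2^2/\dim W_A$. Since $PP^\dagger\le I$, it follows that $\sum_j\|f_{ij}\|^2\le1$ for every $i$. Likewise $Q^\dagger Q\le I$ gives $\sum_i\|g_{ij}\|^2\le1$ for every $j$. The contribution therefore has trace norm at most
$$\sum_{i,j}s_is_j\|f_{ij}\|\|g_{ij}\|\le\Big(\sum_{i,j}s_i^2\|f_{ij}\|^2\Big)^{1/2}\Big(\sum_{i,j}s_j^2\|g_{ij}\|^2\Big)^{1/2}\le1 .$$
This proves (2).

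Now put $z=\|\Psi\|^2=\mathbb E\|w_{xy}\|^2\ge\theta$. Bob's marginal of $\Psi$ is $\bar\rho=\mathbb E_x\rho(x)$. Jensen's inequality and (2) give
$$S(\bar\rho/z)\le2\ln\operatorname{tr}\sqrt{\bar\rho/z}\le2ck\ln4+\ln(1/\theta).$$
Every eigenvalue of $\rho(x)/z$ is at most $1/\theta$, so $-\mathbb E_xS(\rho(x)/z)\le\ln(1/\theta)$. By (E1),
$$\chi(\rho)/z\le2ck\ln4+2\ln(1/\theta)\le(5.6\,c+4.7)(m+1)\le11(m+1)c.$$
The bound (2) is symmetric in the players, so the same argument applies to Alice's marginals. ∎

## 4. A stable transport operator

If two vectors have close marginals on $B$, Uhlmann's theorem gives an operator on the other side that approximately maps one to the other. We need such an operator that also changes little when a register moves across the cut.

For $\psi\in A\otimes B$ and $\varphi\in A'\otimes B$, define $T(\psi,\varphi):A\to A'$ by
$$T(\psi,\varphi)=\int_0^\infty(\varphi_{A'}+s)^{-1}\,\operatorname{tr}_B\big(|\varphi\rangle\langle\psi|\big)\,(\psi_A+s)^{-1}\,ds .$$

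**Lemma 5.** *Suppose $\operatorname{supp}\psi_B\subseteq\operatorname{supp}\varphi_B$, and let $T=T(\psi,\varphi)$.*

(a) *$\|T\|\le1$.*

(b) *For isometries $U,U',V$ on $A,A',B$ respectively,*
$$T\big((U\otimes V)\psi,(U'\otimes V)\varphi\big)=U'TU^\dagger.$$
*For a unit vector $\eta\in E_A\otimes E_B$ shared across the cut, $T(\psi\otimes\eta,\varphi\otimes\eta)$ is $T$ tensored with the projector onto $\operatorname{supp}\eta_{E_A}$.*

(c) *$\|\varphi-T\psi\|^2\le D(\psi_B\|\varphi_B)$.*

(d) *Suppose $B=C\otimes B_0$. Let $\widetilde T:A\otimes C\to A'\otimes C$ be the operator defined by the same vectors when $C$ is moved to the first side. Then*
$$\|(\widetilde T-T\otimes I_C)\psi\|^2\le D(\psi_B\|\varphi_B)-D(\psi_{B_0}\|\varphi_{B_0}).$$

*Proof.* Take Schmidt decompositions $\psi=\sum_i\sqrt{p_i}\,a_i\otimes u_i$ and $\varphi=\sum_j\sqrt{q_j}\,b_j\otimes v_j$. Put $\tau_{ji}=\sqrt{p_iq_j}\,\langle u_i|v_j\rangle$. For $p_i,q_j>0$,
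$$\langle b_j|T|a_i\rangle=\tau_{ji}\int_0^\infty\frac{ds}{(p_i+s)(q_j+s)}=\tau_{ji}\int_0^1\frac{d\lambda}{\lambda p_i+(1-\lambda)q_j}.\tag{3}$$
Indeed, both integrals equal $(\ln p_i-\ln q_j)/(p_i-q_j)$, or $1/p_i$ when $p_i=q_j$. Whenever we complete the Schmidt vectors to bases, the added vectors get $p_i=0$ or $q_j=0$. The corresponding entries of $\tau$ and $T$ are zero.

(a) For $f\in A$ and $g\in A'$ we have $\langle g|T|f\rangle=\int_0^\infty\langle f_s|g_s\rangle\,ds$, where
$$f_s=\sum_i\frac{\sqrt{p_i}\,\langle f|a_i\rangle}{p_i+s}\,u_i,\qquad g_s=\sum_j\frac{\sqrt{q_j}\,\langle g|b_j\rangle}{q_j+s}\,v_j .$$
Since $\int_0^\infty p(p+s)^{-2}ds=1$ for $p>0$, we have $\int\|f_s\|^2ds\le\|f\|^2$ and $\int\|g_s\|^2ds\le\|g\|^2$. Apply Cauchy–Schwarz.

(b) Both claims follow from (3). For the second, note that the right side of (3) is unchanged when $p_i$ and $q_j$ are multiplied by the same positive number.

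(c) For $0<\lambda<1$ and $K:A\to A'$, consider
$$F_\lambda(K)=\lambda\|\varphi-K\psi\|^2+(1-\lambda)\|\psi-K^\dagger\varphi\|^2 .$$
Put $K_{ji}=\langle b_j|K|a_i\rangle$ and $e_{ij}=\lambda p_i+(1-\lambda)q_j$. Expanding gives
$$F_\lambda(K)=\lambda\|\varphi\|^2+(1-\lambda)\|\psi\|^2+\sum_{i,j}\Big(e_{ij}|K_{ji}|^2-2\operatorname{Re}\big(\overline{\tau_{ji}}K_{ji}\big)\Big).$$
So $F_\lambda$ is minimized by the operator $T_\lambda$ with entries $\tau_{ji}/e_{ij}$, where $0/0=0$. By (3), $T=\int_0^1T_\lambda\,d\lambda$.

Complete $(u_i)$ and $(v_j)$ to bases of $B$. The matrix $|\langle u_i|v_j\rangle|^2$ is then doubly stochastic, so
$$\begin{aligned}F_\lambda(T_\lambda)&=\sum_{i,j}|\langle u_i|v_j\rangle|^2\Big(\lambda q_j+(1-\lambda)p_i-\frac{p_iq_j}{e_{ij}}\Big)\\&=\lambda(1-\lambda)\sum_{i,j}|\langle u_i|v_j\rangle|^2\,\frac{(p_i-q_j)^2}{e_{ij}} .\end{aligned}$$
Taylor's formula for $u\ln u$ at $q$ reads
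$$p\ln\frac pq-p+q=\int_0^1\frac{(1-\lambda)(p-q)^2}{\lambda p+(1-\lambda)q}\,d\lambda .$$
Together with (1), this gives
$$\int_0^1F_\lambda(T_\lambda)\,\frac{d\lambda}\lambda=D(\psi_B\|\varphi_B).\tag{4}$$
By convexity, $\|\varphi-T\psi\|^2\le\int_0^1\|\varphi-T_\lambda\psi\|^2d\lambda$. The integrand is at most $F_\lambda(T_\lambda)/\lambda$, which proves (c).

(d) Define $\widetilde F_\lambda$ and $\widetilde T_\lambda$ for the new cut. The value $\widetilde F_\lambda(K)$ is the squared distance between the vectors
$$(\sqrt\lambda\,\varphi,\ \sqrt{1-\lambda}\,\psi)\qquad\text{and}\qquad(\sqrt\lambda\,K\psi,\ \sqrt{1-\lambda}\,K^\dagger\varphi).$$
As $K$ varies, the second vector ranges over a real linear subspace. The minimizer $\widetilde T_\lambda$ gives the orthogonal projection onto this subspace. Also $\widetilde F_\lambda(T_\lambda\otimes I_C)=F_\lambda(T_\lambda)$. Pythagoras' theorem therefore gives
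$$F_\lambda(T_\lambda)-\widetilde F_\lambda(\widetilde T_\lambda)\ge\lambda\|(\widetilde T_\lambda-T_\lambda\otimes I_C)\psi\|^2 .$$
Divide by $\lambda$ and integrate. Apply (4) to both cuts on the left, and convexity on the right. The support condition for the new cut follows by taking a partial trace. ∎

## 5. Corruption at one coordinate

In this section the inputs are single bits $a,b$. The protocol has overall isometry $V^{ab}$, shared state $\eta$, and a proof space $A\otimes B$ of any dimension.

Let $\psi^{00},\psi^{10},\psi^{01}\in A\otimes B$. Let $\psi_t^{ab}$ be the vector after $t$ messages on input $(a,b)$, starting from $\psi^{ab}\otimes\eta$. Define:

- $J_t^A$, the value of $\chi$ on Bob's marginals of $\psi_t^{00}$ and $\psi_t^{10}$;
- $J_t^B$, the value of $\chi$ on Alice's marginals of $\psi_t^{00}$ and $\psi_t^{01}$.

Put
$$\Delta_0=J_0^A+J_0^B,\qquad\Delta_t=|J_t^A-J_{t-1}^A|+|J_t^B-J_{t-1}^B|,\qquad\Gamma=\sum_{t=0}^r\sqrt{\Delta_t}.$$

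**Lemma 6.** *Suppose that*
$$\|\Pi V^{01}(\psi^{01}\otimes\eta)\|^2\ge\tfrac12\|\psi^{01}\|^2,$$
*and that*
$$\|\Pi V^{11}(\zeta\otimes\eta)\|^2\le\tfrac13\|\zeta\|^2\quad\text{for all }\zeta\in A\otimes B.$$
*Then each of $\psi^{00},\psi^{10},\psi^{01}$ has norm at most $120\,\Gamma$.*

*Proof.* Consider any moment before or after a local isometry or a transmission. Write $\phi^{00},\phi^{10},\phi^{01}$ for the three current vectors, and $J^A,J^B$ for the current values of $\chi$. Local isometries do not change these values. Hence at every moment
$$J^A+J^B\le\sum_t\Delta_t\le\Gamma^2.$$

Using an auxiliary qubit on Alice's side, define
$$\varphi=\frac{|0\rangle\phi^{00}+|1\rangle\phi^{10}}{\sqrt2},\qquad K=\sqrt2\,(\langle1|\otimes I)\,T(\phi^{00},\varphi).$$
The operator $K$ acts on Alice's current registers. Bob's marginal of $\varphi$ is the average of his marginals of $\phi^{00}$ and $\phi^{10}$, so Lemma 5 applies. Define $L$ on Bob's current registers symmetrically, from $\phi^{00}$ and $\phi^{01}$. Lemma 5(a,c) and (E2) give
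$$\|K\|,\|L\|\le\sqrt2,\qquad\|K\phi^{00}-\phi^{10}\|\le2\sqrt{J^A},\qquad\|L\phi^{00}-\phi^{01}\|\le2\sqrt{J^B}.\tag{5}$$

Set $\xi=(K\otimes L)\phi^{00}$. Let $\xi_{\rm in}$ and $\xi_{\rm out}$ be its values at the start and just before the final measurement. By Lemma 5(b), $\xi_{\rm in}=\zeta\otimes\eta$ for some $\zeta\in A\otimes B$. The soundness hypothesis therefore applies to it.

*Step 1: $\xi$ approximately follows the run on input $(1,1)$.*

Suppose Alice applies the isometry $U^a$ on input $a$. By Lemma 5(b), $K$ becomes $U^1K(U^0)^\dagger$ and $L$ is unchanged. Since $\phi^{00}$ becomes $U^0\phi^{00}$, the vector $\xi$ becomes exactly $U^1\xi$. The same holds for Bob's isometries.

Now suppose message $t$ is transmitted. The three vectors stay the same, but the cut moves, and $K,L$ become $K',L'$. The two relative entropies in (E2) change in the same direction. Lemma 5(d) therefore gives
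$$\|(K-K')\phi^{00}\|\le2\sqrt{|J_t^A-J_{t-1}^A|},\qquad\|(L-L')\phi^{00}\|\le2\sqrt{|J_t^B-J_{t-1}^B|}.$$
If Alice is the sender, $L$ does not act on the message, so it commutes with both $K$ and $K'$. Hence
$$KL\phi^{00}-K'L'\phi^{00}=L(K-K')\phi^{00}+K'(L-L')\phi^{00}.$$
By (5) and Cauchy–Schwarz, this has norm at most $4\sqrt{\Delta_t}$. The case in which Bob sends is symmetric. Summing over the messages,
$$\|V^{11}\xi_{\rm in}-\xi_{\rm out}\|\le4\Gamma.\tag{6}$$

*Step 2: to Bob, $\xi$ looks like $\phi^{01}$.*

At any moment, let $P$ be a contraction on Bob's registers. Let $\rho^a$ be his marginal of $\phi^{a0}$, so that $\|PL\phi^{a0}\|=\|PL\sqrt{\rho^a}\|_2$. By (5) and (E2),
$$\begin{aligned}\|P\xi-PL\phi^{10}\|&\le2\sqrt{2J^A},\\ \big|\,\|PL\phi^{10}\|-\|PL\phi^{00}\|\,\big|&\le\sqrt2\,\|\sqrt{\rho^1}-\sqrt{\rho^0}\|_2\le2\sqrt{2J^A},\\ \|PL\phi^{00}-P\phi^{01}\|&\le2\sqrt{J^B}.\end{aligned}$$
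Adding these and applying Cauchy–Schwarz,
$$\big|\,\|P\xi\|-\|P\phi^{01}\|\,\big|\le6\sqrt{J^A+J^B}\le6\Gamma.\tag{7}$$

*Step 3: comparing acceptance probabilities.*

We use, in order, completeness with (7) at the end for $P=\Pi$, then (6), then soundness, and then (7) at the start for $P=I$:
$$\frac{\|\psi^{01}\|}{\sqrt2}\le\|\Pi\xi_{\rm out}\|+6\Gamma\le\|\Pi V^{11}\xi_{\rm in}\|+10\Gamma\le\frac{\|\xi_{\rm in}\|}{\sqrt3}+10\Gamma\le\frac{\|\psi^{01}\|}{\sqrt3}+14\Gamma .$$
Since $1/\sqrt2-1/\sqrt3>1/8$, we get $\|\psi^{01}\|\le112\,\Gamma$.

The norm of a vector equals $\|\sqrt\rho\|_2$ for either of its marginals $\rho$. So (E2) gives $\|\psi^{00}\|\le\|\psi^{01}\|+2\Gamma$ and $\|\psi^{10}\|\le\|\psi^{00}\|+2\Gamma$. ∎

## 6. Proof of Theorem 1

### Choosing a coordinate

Sample a *context* $\gamma$ as follows.

1. Choose $j\in[n]$ uniformly. Assign each other coordinate to Alice or Bob, independently and uniformly.
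2. Choose independent uniform $\alpha,\beta\in[0,1]$.
3. Independently mark each of Alice's coordinates with probability $\alpha$, and each of Bob's with probability $\beta$.
4. Give each marked coordinate an independent uniform bit.

The independence of $\alpha$ and $\beta$ will let us apply the chain rule to either player while the other player's superposition stays fixed.

Let $\mathcal X_\gamma$ be the set of strings on $[n]\setminus\{j\}$ that vanish on Bob's coordinates and have the chosen bits on Alice's marked coordinates. Define $\mathcal Y_\gamma$ symmetrically. Write $x^a$ for $x$ with the bit $a$ inserted at position $j$. For $ab\in\{00,10,01\}$, put
$$\psi_\gamma^{ab}=(|\mathcal X_\gamma||\mathcal Y_\gamma|)^{-1/2}\sum_{x\in\mathcal X_\gamma,\ y\in\mathcal Y_\gamma}|x\rangle|y\rangle\,w_{x^ay^b}.$$
This vector lies in $A\otimes B$, where $A=\mathbb C^{\mathcal X_\gamma}\otimes W_A\otimes W_A'$ and $B=\mathbb C^{\mathcal Y_\gamma}\otimes W_B\otimes W_B'$.

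Define a protocol on bits $a,b$: the players run the given protocol on $(x^a,y^b)$, using the registers $|x\rangle$ and $|y\rangle$ only as controls. Its acceptance operator is
$$\sum_{x,y}|x,y\rangle\langle x,y|\otimes M_{x^ay^b}.$$

For $ab=01$ all these input pairs are disjoint, so Lemma 4(a) gives the first hypothesis of Lemma 6. For $ab=11$ they all intersect exactly in $j$, so soundness gives the second. Thus, for every context,
$$\max_{ab}\|\psi_\gamma^{ab}\|\le120\sum_{t=0}^r\sqrt{\Delta_t(\gamma)}.\tag{8}$$

Let $\mu$ be the distribution in which the pairs $(x_i,y_i)$ are independent and equal $00,10,01$ with probabilities $\frac12,\frac14,\frac14$. Put $Z=\mathbb E_\mu\|w_{xy}\|^2>0$. A uniform element of $\mathcal X_\gamma\times\mathcal Y_\gamma$, for a random context with given $j$, is distributed as $\mu$ outside $j$. Hence
$$Z=\mathbb E_\gamma\Big[\tfrac12\|\psi_\gamma^{00}\|^2+\tfrac14\|\psi_\gamma^{10}\|^2+\tfrac14\|\psi_\gamma^{01}\|^2\Big].\tag{9}$$

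### The chain rule

**Lemma 7.** *We have $\mathbb E_\gamma\Delta_0\le44(m+1)c\,Z/n$, and $\mathbb E_\gamma\Delta_t\le6c_tZ/n$ for $1\le t\le r$.*

*Proof.* We bound the contribution of $J^A$. That of $J^B$ is symmetric.

Let $O$ consist of $j$ and Alice's coordinates. Each pair $(O,j)$ with $j\in O$ has probability $\frac2n2^{-n}$. Let $\omega$ consist of $O$, Bob's marked set, and its bits. Given $O$, Bob's data are independent of $j$ and of Alice's marks and bits. So for any function $f$ of the context,
$$\mathbb E_\gamma f=\frac2n\,\mathbb E_\omega\sum_{j\in O}\mathbb E_{R,x_R}f.\tag{10}$$
On the right, $O$ is a uniform subset of $[n]$, the set $R\subseteq O\setminus\{j\}$ is Alice's marked set, and $x_R$ denotes its bits.

Fix $\omega$. It determines a rectangle $\mathcal X\times\mathcal Y$ of disjoint pairs. Here $\mathcal X$ consists of all strings supported on $O$, and $\mathcal Y$ consists of the strings that vanish on $O$ and agree with Bob's marked bits. Let $z_\omega$ be the average of $\|w_{xy}\|^2$ over this rectangle. Then $\mathbb E_\omega z_\omega=Z$.

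For $x\in\mathcal X$, run the protocol from $|\mathcal Y|^{-1/2}\sum_y|y\rangle w_{xy}\otimes\eta$, with Alice using input $x$ and Bob using $|y\rangle$ as a control. Let $\rho_t(x)$ be Bob's marginal after $t$ messages. By Lemma 4(b), (E1) and (E3),
$$\chi(\rho_0)\le11(m+1)c\,z_\omega,\qquad|\chi(\rho_t)-\chi(\rho_{t-1})|\le(2\ln2)\,c_tz_\omega.\tag{11}$$

In the one-bit protocol, Alice keeps her control register throughout. So Bob's marginal of $\psi^{a0}_{\gamma,t}$ is $\mathbb E[\rho_t(x)\mid x_R,\ x_j=a]$, apart from the constant bit $y_j=0$. Define
$$h_t(R)=\mathbb E_{x_R}\,S\big(\mathbb E[\rho_t(x)\mid x_R]\big).$$
By the definition of $\chi$,
$$\mathbb E_{x_R}J_t^A=h_t(R)-h_t(R\cup\{j\}).$$

Give the elements of $O$ independent uniform labels in $[0,1]$. For each $j$, the set of elements with a smaller label than $j$ has exactly the distribution of $R$, with the label of $j$ playing the role of $\alpha$. Summing in order of the labels telescopes:
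$$\sum_{j\in O}\mathbb E_{R,x_R}J_t^A=h_t(\emptyset)-h_t(O)=\chi(\rho_t).$$
By (10),
$$\mathbb E_\gamma J_t^A=\frac2n\,\mathbb E_\omega\chi(\rho_t).$$

At $t=0$, (11) gives $\mathbb E_\gamma J_0^A\le22(m+1)c\,Z/n$.

For $t\ge1$, (E2) shows that $J_t^A-J_{t-1}^A$ is nonnegative in every context if Alice sends message $t$. It is nonpositive in every context if Bob sends it. Therefore (11) gives
$$\mathbb E_\gamma|J_t^A-J_{t-1}^A|=|\mathbb E_\gamma J_t^A-\mathbb E_\gamma J_{t-1}^A|\le(4\ln2)\,c_tZ/n\le3c_tZ/n .$$
Adding the same bounds for $J^B$ proves the lemma. ∎

### Conclusion

Combine (9), (8), the triangle inequality in $L^2$ over $\gamma$, and Lemma 7:
$$\sqrt Z\le120\sum_{t=0}^r\sqrt{\mathbb E_\gamma\Delta_t}\le120\sqrt{\frac Zn}\,\Big(\sqrt{44(m+1)c}+\sum_{t=1}^r\sqrt{6c_t}\Big).$$
Cancel $\sqrt Z$ and use $120\sqrt{44}<800$. This proves the first claim of Theorem 1. The second follows from $\sum_t\sqrt{c_t}\le\sqrt{rc}$ and $r\ge1$. ∎

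## 7. The matching protocol

The protocols of [AW09, Rub18] count intersections in a field of large characteristic, which costs logarithmic factors. We catch large intersections by sampling and quantum search. For small intersections we isolate a common element, and then a fixed field suffices.

We use two published results.

**Search** [AA05]. $\mathrm{DISJ}_N$ has a quantum protocol with error $1/10$ and communication $O(\sqrt N)$, without proof or prior entanglement.

**Multiplicative codes** ([SAKSD01]; see [Rub18, Theorem 2.4]). There are a fixed finite field $\mathbb F$ and a constant $\delta>0$ with the following property. For every $\ell$ there are a length $\ell'=O(\ell)$, a linear map $\mathrm{Enc}:\mathbb F^\ell\to\mathbb F^{\ell'}$, and a linear code $\mathcal C\subseteq\mathbb F^{\ell'}$ of relative distance at least $\delta$, such that:

- the first $\ell$ entries of $\mathrm{Enc}(u)$ equal $u$;
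- every entrywise product $\mathrm{Enc}(u)*\mathrm{Enc}(v)$ lies in $\mathcal C$.

**Lemma 8.** *For $1\le d\le n$ there are $\ell=O(n/d)$ sets $S_1,\dots,S_\ell\subseteq[n]$, each of size at most $d$, such that every nonempty subset of $[n]$ of size at most $n/d^2$ meets some $S_i$ in exactly one element.*

*Proof.* Choose four independent uniformly random maps from $[n]$ to $b=\lceil10n/d\rceil$ buckets. Fix a set of size $s$, where $1\le s\le n/d^2$.

Expose the images of its elements under one map, one at a time. If no bucket receives exactly one of them, then at least $s/2$ of them land in an already occupied bucket. This has probability at most $2^s(s/b)^{s/2}$. So the probability that all four maps fail for some set is at most
$$\sum_{1\le s\le n/d^2}\Big(\frac{en}s\Big)^s16^s\Big(\frac sb\Big)^{2s}=\sum_{1\le s\le n/d^2}\Big(\frac{16ens}{b^2}\Big)^s\le\sum_{s\ge1}(0.16e)^s<1 .$$

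Fix four maps that succeed. Split each bucket into as few pieces of size at most $d$ as possible. There are at most $4(b+n/d)$ pieces, and splitting preserves isolation. ∎

*Proof of Theorem 2.* Take the sets from Lemma 8. For $s\in[d]$, define $u_s\in\mathbb F^\ell$ as follows: its $i$-th entry is the bit of $x$ at the $s$-th element of $S_i$, or $0$ if $|S_i|<s$. Define $v_s$ from $y$ in the same way. Put
$$g=\sum_{s=1}^d\mathrm{Enc}(u_s)*\mathrm{Enc}(v_s)\in\mathcal C .$$
For $i\le\ell$, the entry $g_i$ equals $|x\cap y\cap S_i|$ as an element of $\mathbb F$.

The proof is a word $g'\in\mathbb F^{\ell'}$, given to Bob. It has $O(n/d)$ bits. The players accept if all three of the following tests pass.

1. Bob checks that $g'\in\mathcal C$ and that its first $\ell$ entries vanish.
2. For each of $\lceil2/\delta\rceil$ shared random positions $i\in[\ell']$, Alice sends $\mathrm{Enc}(u_s)_i$ for all $s\in[d]$. Bob computes $g_i$ and checks that $g_i=g_i'$.
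3. They sample $2d^2$ independent uniform coordinates with shared randomness. They use the search protocol to check that their inputs are disjoint on these coordinates.

The communication is $O(d)$. There are three cases.

- If $x\cap y=\emptyset$, the proof $g'=g$ is accepted with probability at least $9/10$.
- If $1\le|x\cap y|\le n/d^2$, then $g_i=1$ for some $i\le\ell$. Any $g'$ passing the first test is a codeword different from $g$. It passes the second test with probability at most $e^{-2}<1/3$.
- If $|x\cap y|>n/d^2$, the sample misses the intersection with probability at most $e^{-2}$. The third test passes with probability at most $e^{-2}+1/10<1/3$. ∎

*Proof of Corollary 3.* Since $r\le c$, Theorem 1 gives $(m+c)c=\Omega(n)$. This implies both $m+c=\Omega(\sqrt n)$ and $c=\Omega(n/(m+\sqrt n))$.

The search protocol gives $\mathrm{QMA}(\mathrm{DISJ}_n)=O(\sqrt n)$. For the tradeoff, let $\kappa\ge1$ be a constant such that the proof in Theorem 2 has at most $\kappa n/d$ bits. If $m<\kappa\sqrt n$, use the search protocol. Otherwise use Theorem 2 with $d=\lceil\kappa n/m\rceil$. In both cases the communication is $O(n/(m+\sqrt n))$. ∎
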